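\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\supp}{supp}

\title{Efficiently List Coloring the Intersection of General Matroids\\ Below the Greedy Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M_1,\dots,M_k$ be general matroids on $n$ elements, and let $\Gamma=\sum_i\chi(M_i)-\min_i\chi(M_i)$. We give a randomized polynomial-time algorithm that colors their intersection from arbitrary lists of size $(1+\eps)\Gamma+O_{k,\eps}(\log n)$. With additive term $O_{k,\eps}(\log^2 n)$, it also works when the colors arrive online. The best published bound for $k$ general matroids is the greedy bound $1+\sum_i(\chi(M_i)-1)$, so asymptotically one matroid becomes free. The leading term is optimal whenever a projective plane of order $k-1$ exists. For ordinary coloring we also show, nonconstructively, that the additive term need not depend on $n$.
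\end{abstract}

\section{Introduction}

Many covering problems, from edge coloring to Rota's Basis Conjecture, ask to split a set into few parts that each satisfy several matroid constraints. Their common form is matroid intersection coloring.

\begin{itemize}
\item We are given independence oracles for $k\ge2$ loopless matroids $M_1,\dots,M_k$ on a set $X$ of $n\ge2$ elements.
\item A coloring is feasible if each color class is independent in every $M_i$. The least possible number of colors is $\chi(\cap_iM_i)$. It is at least $\Delta=\max_i\chi(M_i)$.
\item In the \emph{list} version each element must take a color from its own list. In the \emph{online} version an adversary offers one new color at a time to a set of elements, and the algorithm must decide at once which of them receive it.
\end{itemize}

Our starting point is a theorem of Arndt, Moseley, Pruhs and Zlatin.

\begin{theorem}[\cite{AMPZ}]\label{thm:source}
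If $M_2,\dots,M_k$ are partition matroids, then $\cap_iM_i$ can be colored in polynomial time with $1+\sum_i(\chi(M_i)-1)$ colors, or from any lists of that size.
\end{theorem}

The restriction on the matroids has since been removed. Arndt, Geelen and Swamy \cite{AGS} allowed represented matroids, and Aharoni, Berger, Jo\'o, Kotlar and Ziv \cite{ABJKZ} proved the bound existentially for all matroids. B\'erczi, Chandrasekaran, Chekuri, Liu and Ravi then showed the following.

\begin{theorem}[\cite{BCCLR}]\label{thm:greedy}
For general matroids, $\cap_iM_i$ can be colored in polynomial time from any lists of size $1+\sum_i(\chi(M_i)-1)$, even online.
\end{theorem}

All of these results use the same number of colors. For large $\Delta$ it is believed to be too high by about $\Delta$.

\begin{conjecture}[\cite{ABJKZ}]\label{conj}
For $k\ge3$, $\chi(\cap_iM_i)\le(k-1)\Delta$.
\end{conjecture}

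For $k=2$ the conjectured bound is $\Delta+1$ \cite{AB}. The closest results with a coefficient below $k$ are these.

\begin{itemize}
\item \textbf{Two general matroids.} A randomized algorithm finds an ordinary coloring with $(1+\eps)\Delta$ colors when $\Delta\ge C\eps^{-5}\log n$ \cite{AMPSZ}.
\item \textbf{Hypergraphs.} The proof of the Alon--Kim conjecture \cite{QLS} gives the asymptotic coefficient $k-1+1/k$ for edge coloring $k$-uniform hypergraphs.
\item \textbf{A single color class.} The weighted $k$-matroid intersection LP has integrality gap at most $k-1$ for partition matroids \cite{Furedi,FKS,CL} and for three general matroids \cite{LOSZ}. It has gap at most $k-1+1/k$ in general \cite{CZ}.
\end{itemize}

\subsection{Our Results}

For $b\in\R_+^k$ let $\gamma(b)=\sum_ib_i-\min_ib_i$, and put $\Gamma=\gamma(\chi(M_1),\dots,\chi(M_k))$. Thus $\Delta\le\Gamma\le(k-1)\Delta$. Throughout, $0<\eps\le1$. Our main result is:

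\begin{theorem}\label{thm:main}
There are $C=(k/\eps)^{O(1)}$ and randomized algorithms with the following guarantees for general matroids $M_1,\dots,M_k$.
\begin{enumerate}
\item[(a)] Given lists of size at least $(1+\eps)\Gamma+C\log n$, the first finds a feasible list coloring in expected time polynomial in $n$, $k$ and $1/\eps$.
\item[(b)] The second is online and takes polynomial time per color. With probability at least $1-n^{-2}$, it colors every element by the time the element has been offered $(1+\eps)\Gamma+C\log^2n$ colors. The adversary may be adaptive.
\end{enumerate}
\end{theorem}

For fixed $k$ and $\Delta/\log n\to\infty$, part (a) lowers the guarantee of Theorems \ref{thm:source} and \ref{thm:greedy} from about $k\Delta$ to $(k-1+o(1))\Delta$. Section \ref{sec:tight} shows that this is optimal for infinitely many $k$, already for partition matroids. If we give up lists and efficiency, we can remove the dependence on $n$.

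\begin{theorem}\label{thm:exist}
There is a constant $C=C(k,\eps)$ such that $\chi(\cap_iM_i)\le(1+\eps)\Gamma+C$ for all matroids $M_1,\dots,M_k$.
\end{theorem}

For example, Conjecture \ref{conj} holds for large $\Delta$ whenever two of the matroids have chromatic number at most $(1-\eps)\Delta$. We do not prove the full conjecture, and Theorem \ref{thm:greedy} remains better when $\min_i\chi(M_i)$ is small.

\medskip\noindent\textbf{The difficulty.}
We would like to delete common independent sets so that the chromatic numbers of the remainder fall at the right rate. A good LP rounding is not enough for this. A random star of $K_t$ contains each edge with the ideal probability $2/t$, yet deleting it lowers the fractional arboricity by only $1/2$. For two matroids, \cite{AMPSZ} avoids this through the concentration of swap rounding. Our rounding for $k$ matroids has no concentration guarantee.

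\medskip\noindent\textbf{Our rounding algorithm.}
We round with loss $\gamma(b)$ when the $i$th matroid polytope is scaled by $b_i$. We order the support of an LP vertex as in \cite{FKS,CL}, after refining the matroids as in \cite{LOSZ}. We then make a local-ratio pass with the weight update of Garg, Jordan and Svensson \cite{GJS}. Cong and Zhao \cite{CZ} also use fractional local ratio for this LP.

\medskip\noindent\textbf{Our coloring algorithm.}
A potential measures how far random samples of the uncolored elements are from being colorable. It mixes many sampling rates, and this makes it nearly linear on a sparse random set $G$. Every heavy common independent subset of $G$ then makes the required progress, however it was found.

\medskip\noindent\textbf{Organization of paper.}
Section \ref{sec:prelim} collects standard facts. Section \ref{sec:round} gives the rounding algorithm, and Section \ref{sec:alg} proves Theorem \ref{thm:main}. Section \ref{sec:tight} gives the matching lower bound. Section \ref{sec:exist} proves Theorem \ref{thm:exist}.

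\section{Preliminaries}\label{sec:prelim}

We write $r$ for rank, $\cl$ for closure, $r(S\mid I)=r(S\cup I)-r(I)$, and $a_+=\max(a,0)$. The matroid polytope is $P(M)=\{x\ge0:x(S)\le r(S)\text{ for all }S\}$. Its vertices are the independent sets. For the next two facts see \cite{Schrijver,LOSZ}.

\begin{fact}[Matroid Union]\label{fact:union}
For an integer $t\ge1$, the $t$-colorable sets of $M$ form a matroid, in which $S$ has nullity $\nu_t(S)=\max_{T\subseteq S}(|T|-t\,r(T))$. Thus $\nu_t$ is supermodular with marginal values in $\{0,1\}$, and $S$ is $t$-colorable if and only if $\one_S\in tP(M)$. The value $\nu_t(S)$ can be computed in polynomial time.
\end{fact}

\begin{fact}[Refinement]\label{fact:refine}
Let $x\in bP(M)$ be positive, and call $S$ tight if $x(S)=b\,r(S)$. Take a maximal chain of tight sets and append the ground set if necessary, giving $\emptyset=S_0\subset\dots\subset S_t$. The \textbf{refinement} is $N=\bigoplus_j(M|S_j)/S_{j-1}$, and the sets $S_j\setminus S_{j-1}$ are its \textbf{pieces}. Independent sets of $N$ are independent in $M$, and $x\in bP(N)$. The incidence vector of each tight set is a linear combination of those of the pieces.
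\end{fact}

\begin{definition}[Weighted Rank]
For weights $y\ge0$ and an independent set $I$ of a matroid $N$, let
\[
\rho(y\mid I)=\int_0^\infty r(\{y\ge s\}\mid I)\,ds .
\]
This is the maximum weight of an independent set of $N/I$. Put $\rho(y)=\rho(y\mid\emptyset)$. The \textbf{closure} of $y$ is $\overline y(e)=\max\{s\ge0:e\in\cl\{y\ge s\}\}$.
\end{definition}

Both $\rho$ and the closure are monotone and continuous in $y$. The two descriptions of $\rho$ give the following.

\begin{fact}\label{fact:rho}
\emph{(i)} $\rho$ is convex and $\rho(\overline y)=\rho(y)$.
\emph{(ii)} Raising $y(e)$ to $s$ increases $\rho(y)$ by $(s-\overline y(e))_+$.
\emph{(iii)} $\rho(y\mid I)-\rho(y)$ is nonincreasing in $y$.
\emph{(iv)} If $x\in bP(N)$, then $x\cdot y\le b\rho(y)$.
\end{fact}

\section{Rounding Algorithm for a Single Color}\label{sec:round}

\begin{lemma}\label{lem:round}
Given rational $b_1,\dots,b_k>0$ and weights $w\ge0$, one can find in polynomial time a common independent set $I$ with $w(I)\ge w\cdot x/\gamma(b)$ for all $x\in\bigcap_ib_iP(M_i)$.
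\end{lemma}

\subsection{Algorithm Description}

Suppose $x\in\bigcap_ib_iP(M_i)$. Restrict to $\supp x$, let $N_i$ be the refinement of $M_i$, and let $\rho_i$ be its weighted rank. The next definitions are more general than the algorithm needs, because Section \ref{sec:exist} reuses them.

\begin{definition}[Light Element]
An element $e\in S$ is \textbf{light} in $S$ if some piece $T\ni e$ of some $N_i$ has $x(T\cap S)\le(k-1)x_e$.
\end{definition}

If $1\le|T\cap S|\le k-1$, then an element of $T\cap S$ with the largest $x_e$ is light.

\begin{definition}[Step]
Let $y=(y_1,\dots,y_k)$ be nonnegative weight functions, with \textbf{residual} $g=(w-\sum_iy_i)_+$. A \textbf{step} chooses a set $J$ on which $g>0$, puts $h=g\one_J$, and moves to some $y'$ with $y_i'\ge y_i+h$ for all $i$. Its \textbf{gain} and \textbf{excess} are
\[
\alpha=\sum_i\bigl(\rho_i(y_i+h)-\rho_i(y_i)\bigr)-(k-1)h(X),\qquad
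\xi=\sum_i\bigl(\rho_i(y_i')-\rho_i(y_i+h)\bigr).
\]
\end{definition}

\noindent\textbf{Description of the Rounding Algorithm:}
Let $x$ be a vertex of $\bigcap_ib_iP(M_i)$ maximizing $w\cdot x$. Order $\supp x$ so that each element is light in the suffix that it begins.

\emph{Forward pass.} Start from $y=0$. For each $e$ in order, if $g_e>0$, make the step with $J=\{e\}$ and $y_i'=\overline{y_i+h}$, the closure being taken in $N_i$.

\emph{Backward pass.} Start from $I=\emptyset$. For each step in reverse order, find for each $i$ an independent set $B_i$ of $N_i/I$ of maximum $(y_i+h)$-weight, and add $J\cap\bigcap_iB_i$ to $I$.

\subsection{Algorithm Analysis}

Lemma \ref{lem:forward} compares the forward pass with $w\cdot x$. Lemma \ref{lem:backward} shows that the backward pass collects the gains.

\begin{lemma}\label{lem:forward}
Let $A_1,\dots,A_L$ be disjoint sets such that each $e\in A_t$ is light in $A_{\ge t}=\bigcup_{t'\ge t}A_{t'}$. Starting from $y=0$, make steps in $L$ rounds. Suppose round $t$ uses only sets $J\subseteq A_t$ and ends with $g\le\eta$ on $A_t$. Let $H$ be the sum of all the vectors $h$, and let $\Xi$ be the total excess. Then
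\[
\sum_{e\in A_{\ge1}}x_e(w_e-\eta)\le\gamma(b)\,(H(X)+\Xi).
\]
\end{lemma}

\begin{proof}
Let $y^t$ be the weights after round $t$. After a step with $e\in J$ we have $\sum_iy_i(e)\ge w_e+(k-1)h_e$, so $e$ is never chosen again. Hence
\begin{equation}\label{eq:paid}
w_e-\eta\le\sum_iy_i^t(e)-(k-1)H_e\qquad(e\in A_t).
\end{equation}
Fix a piece $T$ of $N_i$, and let $\rho_T$ be its summand of $\rho_i$. Put $d_t=\rho_T(y_i^t)-\rho_T(y_i^{t-1})$. Let $t_0\le L+1$ be the first index with $x(T\cap A_{\ge t_0})\le b_i$, and let $z$ be the closure of $y_i^{t_0-1}$. By Fact \ref{fact:rho}(ii), each $e\in T\cap A_t$ satisfies $y_i^t(e)\le z(e)+\sum_{t_0\le t'\le t}d_{t'}$. By parts (i) and (iv), $\sum_{e\in T}x_ez(e)\le b_i\sum_{t<t_0}d_t$. Therefore
\[
\sum_t\sum_{e\in T\cap A_t}x_ey_i^t(e)\le\sum_t\min\{b_i,x(T\cap A_{\ge t})\}\,d_t .
\]
Moreover, $d_t$ is at most $H(T\cap A_t)$ plus the part of the excess of round $t$ that arises in $T$.

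Now multiply \eqref{eq:paid} by $x_e$ and sum. The excess gets a coefficient of at most $\max_ib_i\le\gamma(b)$. For $e\in A_t$ with pieces $T_1,\dots,T_k$, the coefficient of $H_e$ is
\[
\sum_i\min\{b_i,x(T_i\cap A_{\ge t})\}-(k-1)x_e .
\]
Since $e$ is light, one of the $k$ terms is at most $(k-1)x_e$. The others sum to at most $\gamma(b)$.
\end{proof}

For a common independent set $I$ of the $N_i$, define $\Val_y(I)=w(I)+\sum_i(\rho_i(y_i\mid I)-\rho_i(y_i))$. Note that $\Val_y(\emptyset)=0$ and $\Val_0(I)=w(I)$.

\begin{lemma}\label{lem:backward}
Consider a step from $y$ to $y'$. Let $B_i$ be independent in $N_i/I$ with $(y_i+h)(B_i)\ge\rho_i(y_i+h\mid I)-\zeta$, and let $J'=J\cap\bigcap_iB_i$. Then $I\cup J'$ is a common independent set, and $\Val_y(I\cup J')\ge\Val_{y'}(I)+\alpha-k\zeta$.
\end{lemma}

\begin{proof}
Independence holds because $J'\subseteq B_i$. We have $w(J')=\sum_iy_i(J')+h(J')$. Each element of $J\setminus J'$ misses some $B_i$, so $\sum_ih(B_i)\le(k-1)h(X)+h(J')$. Since $B_i\setminus J'$ is independent in $N_i/(I\cup J')$,
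\[
w(J')+\sum_i\rho_i(y_i\mid I\cup J')\ge h(J')+\sum_iy_i(B_i)\ge\sum_i\rho_i(y_i+h\mid I)-k\zeta-(k-1)h(X).
\]
Thus $\Val_y(I\cup J')\ge w(I)+\sum_i\bigl(\rho_i(y_i+h\mid I)-\rho_i(y_i+h)\bigr)+\alpha-k\zeta$. Fact \ref{fact:rho}(iii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:round}]
We first show that the order exists. As $x$ is a vertex, the incidence vectors of the pieces span $\R^{\supp x}$. So for each nonempty $S\subseteq\supp x$, their restrictions to $S$ span $\R^S$. These restrictions are dependent, because the pieces of $N_1$ and those of $N_2$ have the same sum. Hence more than $|S|$ pieces meet $S$. Each element lies in $k$ pieces, so one of these pieces meets $S$ in at most $k-1$ elements, and $S$ has a light element. Removing light elements one at a time gives the order.

In the forward pass each $y_i$ equals its closure. So every step has $\alpha=h(X)$ and $\xi=0$. Lemma \ref{lem:forward}, with singletons $A_t$ and $\eta=0$, gives $w\cdot x\le\gamma(b)H(X)$. Lemma \ref{lem:backward}, with $\zeta=0$, gives $w(I)\ge H(X)$. The vertex and the chains can be found by linear programming and submodular minimization. The rest uses the greedy algorithm.
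\end{proof}

\section{Matroid Intersection List Coloring Algorithm}\label{sec:alg}

In this section we prove Theorem \ref{thm:main}. We may assume that $\eps$ is rational. We may also assume that $n$ exceeds a fixed polynomial in $k/\eps$. Otherwise $n\le C\log n$, and it suffices to give each offered color to a single uncolored element.

\subsection{Algorithm Description}

Let $\delta=\eps/30$. Choose an integer $D=(k/\eps)^{O(1)}$ with $D\ge k/\delta^2$ and $(4/\delta)e^{-\delta^3D/(4k)}\le\delta/k$. Let $c=1+\delta$, and let $L$ be least with $c^L\ge n^7$. Put
\[
\theta=1-\frac\delta L,\quad \ell=\Bigl\lceil\frac{DL}\delta\Bigr\rceil,\quad
\Lambda=\Bigl\lceil\frac\Gamma{1-11\delta}\Bigr\rceil+\ell,\quad
\beta_i=\frac{\chi(M_i)}\Lambda+\frac\delta k,\quad b_i=(1+8\delta)\beta_i .
\]
Then $\gamma(\beta)\le1-10\delta$, and so $\gamma(b)\le1-2\delta$.

An uncolored element $e$ that has been offered $o_e$ colors has
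\[
x_e=\frac1{\max\{\Lambda-o_e,\ell\}},\qquad \pi_e=\ell x_e,\qquad \psi_e=(1+1/\ell)^{(o_e-\Lambda+\ell)_+}.
\]
For a colored element all three numbers are $0$. Thus $x_e$ is the rate at which $e$ should be served, and $\psi_e$ grows once $e$ is overdue.

\begin{definition}[Potential]
For $p\in[0,1]^X$, let $R(p)$ contain each $e$ independently with probability $p_e$. Let $t_i=\lceil(1+\delta)\beta_i\ell\rceil$, and let $\nu^i_t$ denote $\nu_t$ for $M_i$. Define
\[
F(p)=\sum_i\E\,\nu^i_{t_i}(R(p)),\qquad \Phi(p)=\sum_{j=0}^Lc^jF(\theta^jp).
\]
The \textbf{potential} is $\Phi(\pi)+\psi(X)$.
\end{definition}

Here $F$ is a multilinear extension in the sense of \cite{CCPV}. By Fact \ref{fact:union}, all partial derivatives of $F$ and $\Phi$ are nonnegative and nondecreasing, and $\partial_eF\le k$.

\medskip\noindent\textbf{Description of the Online Algorithm:}
Suppose a new color is offered to a set $S$ of uncolored elements. Let $x,\pi,\psi$ be the values before the offer. Let $\pi',\psi'$ be the values after increasing $o_e$ on $S$.
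\begin{enumerate}
\item Form $G\subseteq S$ by including each $e$ independently with probability $Dx_e$.
\item For $e\in G$, put $w_e=\pi'_e\,\partial_e\Phi(\pi'\one_{X\setminus G})+\psi'_e$.
\item Apply Lemma \ref{lem:round} to the matroids $M_i|G$, with $b$ and $w$. Give the color to the resulting set $I$.
\end{enumerate}

\subsection{Algorithm Analysis}

Lemma \ref{lem:sample} says that random samples are nearly colorable. Lemma \ref{lem:invariant} says that $x$ is feasible while the potential is small. Lemma \ref{lem:drift} says that the potential then grows slowly.

\begin{lemma}\label{lem:sample}
Let $p\in[0,1]^X\cap aP(M)$, and let $t\ge(1+\delta)a$ be an integer. Then $\E\,\nu_t(R(p))\le(4/\delta)e^{-\delta^2a/4}\,p(X)$.
\end{lemma}

\begin{proof}
Write $R=R(p)$ and $\lambda=\delta/2$. The nullity $\nu_t(R)$ is the maximum of $|R\cap\cl B|-t|B|$ over independent sets $B\subseteq R$. Also $p(\cl B)\le a|B|$ and $e^\lambda-1\le\lambda+\lambda^2$. Summing over all independent sets $B$ gives
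\[
\E\,e^{\lambda\nu_t(R)}\le\sum_B\Bigl(\prod_{f\in B}p_f\Bigr)e^{|B|(\lambda+(e^\lambda-1)a-\lambda t)}\le\exp\bigl(p(X)\,e^{\lambda-\delta^2a/4}\bigr).
\]
Now apply Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:invariant}
The initial potential is at most $2n$. If the potential is at most $n^7$, then $x\in(1+4\delta)\beta_iP(M_i)$ for all $i$, and every uncolored $e$ has $o_e\le\Lambda+7\ell\log_2n$.
\end{lemma}

\begin{proof}
Initially $\psi(X)=n$ and $\pi\in\beta_i\ell P(M_i)$, where $\beta_i\ell\ge\delta DL/k$. Lemma \ref{lem:sample} and the choice of $D$ give $F(\pi)\le\delta^Ln$. So $\Phi(\pi)\le(L+1)(c\delta)^Ln\le n$.

If the potential is at most $n^7$, then $F(\theta^L\pi)\le1$. For nonempty $T$ this gives $\theta^L\pi(T)-t_ir_i(T)\le1\le r_i(T)$. We have $\theta^L\ge1-\delta$ and $t_i+1\le(1+2\delta)\beta_i\ell$, so $x(T)\le(1+4\delta)\beta_ir_i(T)$. The last claim follows from $\psi_e\le n^7$.
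\end{proof}

\begin{lemma}\label{lem:drift}
If the potential is at most $n^7$ before an offer, then its expected increase is at most $2kn$.
\end{lemma}

\begin{proof}
For $e\in S$ put $m_e=\pi'_e\partial_e\Phi(\pi')+\psi'_e$, and let $m$ vanish outside $S$. We have $\pi'_e-\pi_e\le x_e\pi'_e$ and $\psi'_e-\psi_e\le x_e\psi'_e$. Since the partial derivatives are nondecreasing, increasing the counters raises the potential by at most $x\cdot m$. For the same reason, $w\le m$ on $G$, and coloring $I\subseteq G$ lowers the potential by at least $w(I)$. It remains to show that $\E\,w(I)\ge x\cdot m-2kn$.

We first compare $w$ with $m$. Shifting the index in the definition of $\Phi$ gives
\[
\partial_e\Phi(\theta p)=\sum_{j=0}^L(c\theta)^j\partial_eF(\theta^{j+1}p)\ge\frac{\partial_e\Phi(p)-k}{c\theta}.
\]
The function $\partial_e\Phi$ is multilinear and does not depend on coordinate $e$. Each element enters $G$ with probability at most $D/\ell\le1-\theta$. Hence
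\[
\E[w_e\mid e\in G]\ge\pi'_e\partial_e\Phi(\theta\pi')+\psi'_e\ge(1-\delta)m_e-k,
\]
and so $\E\,w(G)\ge D\bigl((1-\delta)\,x\cdot m-kn\bigr)$.

Next we find a feasible point on $G$. Let $a_i=(1+4\delta)\beta_iD\ge\delta D/k$ and $s_i=\lceil(1+\delta)a_i\rceil$, so that $s_i\le b_iD$. Let $G_i$ be a subset of $G$ that is $s_i$-colorable in $M_i$ and has maximum $m$-weight. By the greedy algorithm for the union matroid,
\[
m(G\setminus G_i)=\int_0^\infty\nu^i_{s_i}(G\cap\{m\ge s\})\,ds .
\]
Lemma \ref{lem:invariant} gives $Dx\in a_iP(M_i)$. By Lemma \ref{lem:sample}, the integral has expectation at most $(\delta/k)D\,x\cdot m$.

The point $z=\one_{G_1\cap\dots\cap G_k}/D$ lies in every $b_iP(M_i)$. Since $w\le m$, we obtain $\E\,[w\cdot z]\ge(1-2\delta)\,x\cdot m-kn$. Finally, Lemma \ref{lem:round} gives $w(I)\ge w\cdot z/(1-2\delta)$.
\end{proof}

\subsection{Runtime Analysis and Proof of Theorem \ref{thm:main}}

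The first term of $w_e$ is the mean of a random variable in $[0,2k(L+1)n^7]$ that can be sampled in polynomial time. So polynomially many samples give a nonnegative estimate of $w_e$ with expected absolute error at most $1$. Since $b_i\le1$, using these estimates in step 3 weakens the bound on $\E\,w(I)$ by at most $3n$. The implemented algorithm therefore satisfies Lemma \ref{lem:drift} with $4kn$ in place of $2kn$. It takes polynomial time per offer.

Ignore offers with $S=\emptyset$, and stop the analysis when the potential first exceeds $n^7$. By Lemma \ref{lem:invariant}, there are at most $n(\Lambda+7\ell\log_2n+1)\le n^3$ offers before it stops. The expected value of the stopped potential is at most $2n+4kn^4\le n^5$. By Markov's inequality, with probability at least $1-n^{-2}$ the potential never exceeds $n^7$. As $\ell=(k/\eps)^{O(1)}\log n$ and $\Lambda\le(1+18\delta)\Gamma+\ell+1$, Lemma \ref{lem:invariant} proves part (b).

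For part (a), first trim the lists to the stated size, and reserve each color independently with probability $\delta$. If $C$ is large enough, the Chernoff bound shows that with probability at least $3/4$ every list has at least $\Lambda$ unreserved colors and at least $k\ell$ reserved ones. Offer the unreserved colors to the online algorithm. Afterwards each uncolored element has $x_e=1/\ell$. If the potential stayed at most $n^7$, then by Lemma \ref{lem:invariant} the uncolored set is $\ell$-colorable in every $M_i$. Theorem \ref{thm:greedy} colors it with the reserved colors. We repeat until an attempt succeeds. \qed

\section{Tightness}\label{sec:tight}

The following example is standard; see \cite{Furedi,ABJKZ}. Take a projective plane of order $k-1$ and delete a point together with the $k$ lines through it. These lines split the other points into $k$ sides. The remaining $(k-1)^2$ lines meet each side once, and they meet each other.

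Let $X$ consist of $t$ copies of each remaining line. Let $M_i$ be the partition matroid that allows one element through each point of side $i$. Then $\chi(M_i)=(k-1)t$, while no two elements can share a color. So $\chi(\cap_iM_i)=n=(k-1)\Delta=\Gamma$. Since $\log n=o(\Gamma)$ as $t\to\infty$, the term $\Gamma$ in Theorems \ref{thm:main} and \ref{thm:exist} cannot be replaced by a smaller multiple of $\Gamma$.

\section{Removing the Dependence on $n$}\label{sec:exist}

To prove Theorem \ref{thm:exist}, we choose many color classes at once. We put prices on flats and let the rounding algorithm respond to them. If the response changes only slightly across each discontinuity, a fixed point theorem yields a response that is good for all flats. The use of the complex of flats follows \cite{AB}.

\subsection{Thin Points}

The first lemma is iterative rounding in the style of \cite{BF,LOSZ}.

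\begin{lemma}\label{lem:thin}
Let $Q\subseteq[0,1]^V$ be a polytope, let $z^0\in Q$, and let $R_1,\dots,R_k$ be loopless matroids on $V$. Let $v(z)$ denote either $z$ or $\one-z$, and suppose $v(z^0)\in d_iP(R_i)$ for all $i$. For each $K\ge1$ there is $z\in Q$ such that $v(z)\in(d_i+K+1)P(R_i)$ for all $i$, and
\[
\dim(\mathcal D\cap\R^S)\le k|S|/K\qquad\text{for all }S\subseteq V .
\]
Here $\mathcal D$ is the linear space parallel to the minimal face of $Q$ containing $z$.
\end{lemma}

\begin{proof}
Add $1/|V|$ to each coordinate of $v$, and add $1$ to each $d_i$. Now $v$ is positive. We move $z$ from $z^0$, always within its minimal face, so $\mathcal D$ can only shrink.

Let $Y$ be the smallest maximizer of the supermodular function $f(S)=\dim(\mathcal D\cap\R^S)-k|S|/K$. This set can only shrink too. Indeed, let $f',Y'$ belong to a subspace of $\mathcal D$. Then $f-f'$ is nondecreasing, so
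\[
f'(Y')-f'(Y\cap Y')\le f(Y')-f(Y\cap Y')\le f(Y\cup Y')-f(Y)\le0,
\]
which forces $Y'\subseteq Y$.

For each $i$ we keep a partition of $V$ into minors $T$ of $R_i$ along a chain, starting with $R_i$ itself. Call $T$ active if $|T\cap Y|>K$. We maintain $v(z)|_T\in d_iP(T)$ for active $T$. Suppose $Y\ne\emptyset$. Then $\dim(\mathcal D\cap\R^Y)>k|Y|/K$, which is at least the number of active minors. So some nonzero direction in $\mathcal D\cap\R^Y$ preserves $v(z)(T)$ for all active $T$. Follow it until the face shrinks or a nonempty proper subset $S$ of an active $T$ is tight. In the second case, replace $T$ by $T|S$ and $T/S$. Both inherit the invariant, and both are loopless because $v>0$.

The process ends with $Y=\emptyset$, which gives the dimension bound. Once $T$ is inactive, at most $K$ of its coordinates change, each by at most $1$. As $T$ is loopless, at the end $v(z)|_T\in(d_i+K)P(T)$. Summing along the chain proves the lemma.
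\end{proof}

\begin{definition}[Thin Point]
A point $x$ with refinements $N_1,\dots,N_k$ is \textbf{$\delta$-thin} if, for each $S\subseteq\supp x$, the vectors in $\R^S$ that sum to zero on every piece form a space of dimension at most $\delta|S|$.
\end{definition}

A thin point need not have a light element. As in Brooks' theorem, discarding one element creates many. Fix an integer $s\ge2$. A sequence of distinct elements of $S$ is \textbf{removable} in $S$ in two cases. The first is that it is a single light element. The second is that it has length $s$, and each term after the first is light in $S$ minus the earlier terms. In the second case we call the first term \textbf{discarded}.

\begin{lemma}\label{lem:removable}
For all $k,s$ there are $\delta,\kappa>0$ with the following property. If $x$ is $\delta$-thin, $S\subseteq\supp x$, and $Z$ meets every sequence removable in $S$, then $|Z|\ge\kappa|S|$.
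\end{lemma}

\begin{proof}
Restrict all pieces to $S$ and drop the empty ones. By thinness there are at least $(1-\delta)|S|$ pieces, so $\sum_T(|T|-k)\le k\delta|S|$. Each piece of size below $k$ contains a light element, so there are at most $k|Z|$ such pieces. Call an element irregular if it lies in a piece of size other than $k$. It follows that at most $2k^3(|Z|+\delta|S|)$ elements are irregular.

Join two elements if they share a piece of size $k$. In this graph, a ball of radius $s$ has at most $k^{2s}$ elements. Let $e$ lie in a component with at least $s$ elements. Any nonempty proper subset of the component splits some piece of size $k$, so its removal leaves a light element in that piece. Hence $e$ begins a removable sequence within distance $s$ of $e$, and $e$ is within distance $s$ of $Z$.

Now consider a component $Y$ with fewer than $s$ elements and no irregular element. It is covered by exactly $|Y|$ pieces, all contained in $Y$, and their incidence vectors are dependent. So $Y$ supports a nonzero vector that sums to zero on every piece. By thinness there are at most $\delta|S|$ such components. Altogether,
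\[
|S|\le s\delta|S|+k^{2s}\bigl(|Z|+2k^3(|Z|+\delta|S|)\bigr),
\]
which proves the lemma for small $\delta$.
\end{proof}

\subsection{Rounding with Few Discontinuities}

Let $\Omega$ be a compact subset of a Euclidean space. Let $u(p)\ge1$ be the number of distinct values among the coordinates of $p$. Note that $u(q)\ge u(p)$ for all $q$ near $p$.

\begin{definition}[Tame Family]
A \textbf{family} $Y$ assigns to each $p\in\Omega$ a subset $Y(p)$ of a finite set of items. Let $\partial Y(p)$ be the set of items whose membership is not constant on any neighborhood of $p$. Put $Y^+=Y\cup\partial Y$ and $Y^-=Y\setminus\partial Y$. The family is \textbf{tame} if $|\partial Y(p)|=O(u(p))$.
\end{definition}

Implicit constants never depend on $\Omega$ or on the matroids. Unions and differences of boundedly many tame families are tame. For $q$ near $p$ we have $Y^-(p)\subseteq Y^-(q)\subseteq Y^+(q)\subseteq Y^+(p)$.

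\begin{fact}[Greedy Is Stable]\label{fact:greedy}
Order the items of a matroid. Let $\mathrm{gr}(Y)$ be the set of items of $Y$ not spanned by earlier items of $Y$. If $Y_0\subseteq Y\subseteq Y_1$, then $\mathrm{gr}(Y_1)\cap Y_0\subseteq\mathrm{gr}(Y)\cap Y_0\subseteq\mathrm{gr}(Y_0)$. The outer two sets differ in at most $|Y_1\setminus Y_0|$ items. In particular, $\mathrm{gr}$ preserves tameness.
\end{fact}

The size bound holds because $|\mathrm{gr}(Y_1)|\ge|\mathrm{gr}(Y_0)|$. The next lemma runs any process that only adds items at all points of $\Omega$ simultaneously.

\begin{lemma}\label{lem:fill}
Suppose we are given a relation ``$a$ is addable to $Y$ at $p$'', which requires $a\notin Y$. Suppose it is preserved by shrinking $Y$ and by small perturbations of $p$. Prescribe a neighborhood $O_p$ of each point $p$. Then there is a family $Y$ with $|\partial Y|\le2u$ such that, for every $q$:
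\begin{enumerate}
\item[(i)] $Y(q)$ is built from $\emptyset$ by adding items that are addable at $q$;
\item[(ii)] there are a point $p$ with $q\in O_p$ and a set $Z$ with $|Z\setminus Y(q)|\le2u(q)$ such that nothing is addable to $Z$ at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $Y=\emptyset$ and run one more stage than there are items. In a stage, label each $p$ by an item addable to $Y^+(p)$ at $p$, or leave it blank if there is none. Choose an open cube around $p$ so small that its points $q\in\Omega$ satisfy
\[
q\in O_p,\qquad u(q)\ge u(p),\qquad Y^-(p)\subseteq Y(q)\subseteq Y^+(p),
\]
and that the label of $p$ is addable to $Y^+(p)$ at $q$. Finitely many of the half-size cubes cover $\Omega$. Enlarge them slightly, so that no real number is a facet coordinate of two different cubes, in this or any earlier stage. Order these cubes, and add to $Y(q)$ the label of the first cube containing $q$. This gives (i).

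Over all stages, $q$ lies on the boundary of at most $u(q)$ cubes. If it lies on $j\ge1$ boundaries in a stage, then at most $j+1\le2j$ labels of that stage occur near $q$. If $j=0$, the label is constant near $q$. So $|\partial Y|\le2u$ at all times. Finally, $q$ receives a blank in some stage, from a cube centered at some $p$. The set $Z=Y^+(p)$ of that stage satisfies (ii).
\end{proof}

\begin{lemma}\label{lem:band}
For all $k$ and $0<\eta<1$ there is $\delta>0$ with the following property. Let $x\in\bigcap_ib_iP(N_i)$ be $\delta$-thin, with $\gamma(b)=1$. Let $S\subseteq\supp x$ be a tame family, and let $w:\Omega\to[0,1]^X$ be continuous. Then there is a tame family $I\subseteq S$ of common independent sets of the $N_i$ such that, at every point,
\[
w(I)\ge\sum_{e\in S}x_ew_e-5\eta|S|-O(u).
\]
The implicit constants depend only on $k$, $\eta$ and the tameness constant of $S$.
\end{lemma}

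\begin{proof}
We run the three parts of the rounding algorithm, each in a bounded number of stages. When we use Lemma \ref{lem:fill}, we take $O_p$ so small that, on it, $u\ge u(p)$, the given families lie between their lower and upper sets at $p$, and the given continuous functions are nearly constant.

\medskip\noindent\emph{Ordering.}
Apply Lemma \ref{lem:removable} with $s=\lceil1/\eta\rceil$. Let the items be sequences. A sequence is addable to $Y$ at $p$ if it lies in $S^-(p)$, is removable in $S^+(p)$, and is disjoint from the members of $Y$. Take $p$ and $Z$ from Lemma \ref{lem:fill}(ii). The elements of the members of $Z$, together with $\partial S(p)$, meet every sequence removable in $S^+(p)$. So $Y(q)$ covers at least $\kappa|S(q)|-O(u(q))$ elements.

Delete these elements and repeat. After a bounded number of repetitions, at most $\eta|S|+O(u)$ elements remain. At most $\eta|S|$ elements were discarded. Group the other deleted elements by repetition, and then by position in their sequence. This gives boundedly many tame families $A_1,\dots,A_L$ that cover all but $2\eta|S|+O(u)$ elements of $S$. Each $e\in A_t$ is light in $A_{\ge t}$.

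\medskip\noindent\emph{Forward pass.}
We keep each $y_i$ continuous in $p$, with values in $[0,1]$. Consider a step of the round with set $A=A_t$. For a set $Z$ put
\[
\sigma_e(Z)=\sum_i\bigl(\overline{y_i+g\one_Z}(e)-y_i(e)\bigr),
\]
which is continuous in $p$. Call $e\notin Y$ addable to $Y$ at $p$ if $e\in A^-(p)$, $g_e>\eta$ and $\sigma_e(Y)<\eta^2$. Let $J$ be the family from Lemma \ref{lem:fill}. By Fact \ref{fact:rho}(ii), each addition of an element $e$ increases $\sum_i\rho_i(y_i+g\one_Y)$ by at least $kg_e-\eta^2\ge(k-\eta)g_e$. Hence $\alpha\ge(1-\eta)h(X)$.

To define $y'$, fix $q$ and take $p$ and $Z$ from Lemma \ref{lem:fill}(ii). Put $Z_q=Z\cup\partial A(p)\cup\partial A(q)\cup J^+(q)$. Then at $q$, and throughout a neighborhood of $q$, we have $J\subseteq Z_q$, $|Z_q\setminus J|=O(u)$, and
\[
g_e<2\eta\quad\text{or}\quad\sigma_e(Z_q)>\eta^2/2\qquad\text{for each }e\in A .
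\]
For $e\in Z_q$ the last claim holds because $\sigma_e(Z_q)\ge g_e$. Any other $e\in A$ lies in $A^-(p)$ and was not addable to $Z$ at $p$.

Let $(\varphi_q)$ be a finite partition of unity subordinate to these neighborhoods, and put $y_i'=\sum_q\varphi_q\,\overline{y_i+g\one_{Z_q}}$. This is continuous, and $y_i+h\le y_i'\le1$. By Fact \ref{fact:rho}(i), the excess is $O(u)$. If $e\in A$ has $g_e\ge2\eta$, then $\sum_iy_i(e)$ grows by more than $\eta^2/2$. So after $\lceil2/\eta^2\rceil$ steps we have $g<2\eta$ on $A$, and we end the round. Since $x,w\le\one$, Lemma \ref{lem:forward} gives
\[
H(X)\ge\sum_{e\in S}x_ew_e-4\eta|S|-O(u).
\]

\noindent\emph{Backward pass.}
Given a step and a tame family $I$, we need a tame and nearly optimal $B_i$. Let the items be the pairs $(e,j)$ with $j\in[n]$. Call $(e,j)\notin Y$ addable at $p$ if $j/n<y_i(e)+g_e\one_{J^-(p)}(e)$. In the family $Y$ from Lemma \ref{lem:fill}, every item has $j/n<(y_i+h)(e)$. Also, for all but $O(u)$ elements $e$, it contains every $(e,j)$ with $(j+1)/n\le(y_i+h)(e)$.

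Regard the items as parallel copies of the elements. Run the greedy algorithm of $N_i$ on $I$, followed by $Y$ in a fixed order of decreasing $j$. The elements selected from $Y$ form an independent set $B_i$ of $N_i/I$, whose $(y_i+h)$-weight is within $O(u)$ of the maximum. It is tame by Fact \ref{fact:greedy}.

Applying Lemma \ref{lem:backward} to all steps gives a tame $I$ with $w(I)\ge(1-\eta)H(X)-O(u)$. Since $H(X)\le|S|$, the lemma follows.
\end{proof}

\subsection{The Fixed Point Argument}

\begin{lemma}\label{lem:fixed}
For all $k$ and $\eta>0$ there are $\delta,s,C$ with the following property. Let $\chi(M_i)\le\Delta$ for all $i$, and let $x\in\bigcap_ib_iP(N_i)$ be $\delta$-thin, with $\gamma(b)=1$. Suppose $X$ is partitioned into $X^1,\dots,X^s$ so that each piece of each $N_i$ lies in one part, and $\one_{X^j}\in(3\Delta/s)P(M_i)$ for all $i,j$. If $\one-x\in a_iP(M_i)$ for all $i$, then some common independent set $I$ of the $N_i$ has
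\[
\one_{X\setminus I}\in(a_i+\eta\Delta+C)P(M_i)\qquad\text{for all }i .
\]
\end{lemma}

\begin{proof}
Let $r$ be the rank function of $M_1\oplus\dots\oplus M_k$ on $X\times[k]$. Let $\mathcal K$ be the order complex of its nonempty flats. A point $p\in\mathcal K$ is a convex combination $\sum_F\lambda_FF$ of a chain of flats. It gives $(e,i)$ the price $\pi(e,i)=\sum_{F\ni(e,i)}\lambda_F$. Put
\[
w_e=\sum_i\pi(e,i),\qquad \mu_e=\max_i\pi(e,i),\qquad R(\theta)=r(\{\pi\ge\theta\}),\qquad r(p)=\sum_F\lambda_Fr(F).
\]
Then $r(p)=\int_0^\infty R\ge1$ and $w(X)\le\Delta r(p)$. At most $R(\theta)$ distinct prices are at least $\theta>0$. We first construct a family $I$ of common independent sets on $\mathcal K$ with
\begin{equation}\label{eq:response}
w(I^-(p))\ge w\cdot x-(\eta\Delta+O(1))\,r(p).
\end{equation}
To do so we separate the weights into bands, as in weighted-to-unweighted reductions \cite{GP,DG}.

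\medskip\noindent\emph{Bands.}
Choose $K>4$ and $s$ large in terms of $k$ and $\eta$. Fix distinct numbers $\omega_e\in(1,2)$. Say that $e$ has level $l\ge0$ if $\omega_eK^{-l-1}\le\mu_e<\omega_eK^{-l}$. We ignore the levels above $\lceil\log_Kn\rceil$, which carry total weight $O(1)$.

In $X^j$ we also ignore the levels $l\equiv j\pmod s$. At most $(3\Delta/s)R(\theta)$ elements of $X^j$ have $\mu_e\ge\theta$. Writing $\mu_e=2\int_{\mu_e/2}^{\mu_e}d\theta$, we see that level $l$ of $X^j$ has weight at most $(6k\Delta/s)\int R$, where the integral is over $[K^{-l-1}/2,\,2K^{-l}]$. No point lies in three of these intervals. So the weight ignored in this way is at most $12k\Delta r(p)/s$.

A band $B$ consists of an index $j$ and a maximal interval $[l_1,l_2]$ of levels not ignored in $X^j$. Let $S_B$ be the set of elements of $X^j\cap\supp x$ with these levels. Put $t_B=2kK^{-l_1}$ and $\theta_B=K^{-l_2-2}$. On $S_B$ we have $K\theta_B\le w_e\le t_B$. Also $t_B\le2kK^s\theta_B$.

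Let $\Omega_B$ be the set of truncated price vectors $(\pi-\theta_B)_+$. The family $S_B$ depends only on this vector. It is tame on $\Omega_B$, because the $\omega_e$ are distinct. Apply Lemma \ref{lem:band} on $\Omega_B$, with accuracy $K^{-s}/(10k)$ and with weights $\min\{1,\sum_i(\pi(e,i)-\theta_B)_+/t_B\}$. This also fixes $\delta$. We obtain families $I_B\subseteq S_B$ on $\mathcal K$ with $|\partial I_B|=O(u_B)$, where $u_B=1+R(\theta_B)$, and
\[
w(I_B^-)\ge\sum_{e\in S_B}x_ew_e-\frac{k+1}K\,w(S_B)-O(\theta_Bu_B).
\]
For fixed $j$ the $\theta_B$ are distinct powers of $1/K$. Since $\theta R(\theta)\le2\int_{\theta/2}^\theta R$, we have $\sum_B\theta_Bu_B=O(r(p))$.

\medskip\noindent\emph{Merging the bands.}
For each $j$, list the sets $I_B$ from the heaviest band to the lightest, using a fixed order within each band. Keep the elements that are not spanned by earlier ones in any $N_i$. Let $I$ be the set of kept elements, over all $j$. It is a common independent set.

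Write $B'\succ B$ if $B'$ is a heavier band with the same $j$. By Fact \ref{fact:greedy}, at most $k\bigl(|\partial I_B|+\sum_{B'\succ B}|I_{B'}^+|\bigr)$ elements of $I_B^-$ lie outside $I^-$, and each weighs at most $t_B$. For fixed $B'$ we have $\sum_{B\prec B'}t_B\le4k\theta_{B'}$ and $\theta_{B'}|I^+_{B'}|\le w(S_{B'})/K+O(\theta_{B'}u_{B'})$. So merging loses at most $4k^2w(X)/K+O(r(p))$. For large $K$ and $s$, these estimates prove \eqref{eq:response}.

\medskip\noindent\emph{The fixed point.}
For $J\subseteq X$ and $F=\bigcup_i(F_i\times\{i\})$, let
\[
f_J(F)=\sum_i\bigl(|F_i\setminus J|-(a_i+\eta\Delta+C)\,r_i(F_i)\bigr).
\]
Extend $f_J$ linearly to $\mathcal K$. For large $C$, inequality \eqref{eq:response} and $\one-x\in a_iP(M_i)$ give $f_{I^-(p)}(p)<0$. So $p$ has a neighborhood $U_p$ on which $f_{I^-(p)}<0$ and $I\supseteq I^-(p)$.

Suppose the lemma fails. Then $\max f_J>0$ for every common independent set $J$. As $f_J$ is supermodular, it has a largest maximizer $F(J)$, which is a nonempty flat. If $J'\subseteq J$, then $f_{J'}-f_J$ is nondecreasing, and so $F(J')\supseteq F(J)$.

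Triangulate $\mathcal K$ so finely that each simplex lies in some $U_p$. For a simplex $\tau$, let $J_\tau$ be the intersection of the sets $I(v)$ over its vertices $v$. Send the barycenter of $\tau$ to the vertex $F(J_\tau)$ of $\mathcal K$. Chains of simplices go to chains of flats, so this extends to a continuous map $\mathcal K\to\mathcal K$. The complex $\mathcal K$ is a cone, so the Lefschetz theorem gives a fixed point $q$.

Let $q\in\tau\subseteq U_p$. Then $q$ is a convex combination of flats $F(J_{\tau'})$ with $\tau'\subseteq\tau$. Since $J_{\tau'}\supseteq I^-(p)$, the function $f_{I^-(p)}$ is positive at each of these flats. Hence $f_{I^-(p)}(q)>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}

Choose $D\ge10k$ large in terms of $k$ and $\eps$, and then choose $\eta$ small. Take $\delta,s,C$ from Lemma \ref{lem:fixed}. Suppose $\Delta$ exceeds a large constant $\Delta_0$, and put $m=\lfloor\Delta/D\rfloor$ and $d_i=\chi(M_i)$. We show that $m$ colors lower $\Gamma$ by at least $m/(1+\eps)$.

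First we split $X$. Apply Lemma \ref{lem:thin} with $K=3k$ to the polytope of fractional assignments of $X$ to $m$ classes. Start from the uniform point, take $v(z)=z$, and let $R_i$ be the direct sum of $m$ copies of $M_i$. A fractional coordinate would give a direction supported on two coordinates, so the result is integral. Thus $X$ is partitioned into $X_1,\dots,X_m$ with $\one_{X_j}\in(d_i/m+4k)P(M_i)$.

Let $M_i'=\bigoplus_jM_i|X_j$, let $\Gamma'=\Gamma+4k(k-1)m$, and let $b_i=(d_i+4km)/\Gamma'$. Then $\gamma(b)=1$, and $(m/\Gamma')\one$ lies in $Q=\bigcap_ib_iP(M_i')$. Apply Lemma \ref{lem:thin} again from this point, with $v(z)=\one-z$, $R_i=M_i$ and $K=k/\delta$. We get $x\in Q$ with $\one-x\in a_iP(M_i)$, where $a_i=d_i(1-m/\Gamma')+k/\delta+1$.

Obtain $N_i$ by refining each summand of $M_i'$ on $\supp x$. By Fact \ref{fact:refine}, every vector on $\supp x$ that sums to zero on all pieces lies in $\mathcal D$. So $x$ is $\delta$-thin. Group the $m$ classes as evenly as possible into $X^1,\dots,X^s$. The hypotheses of Lemma \ref{lem:fixed} now hold.

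The set $I$ from that lemma is the union of the $m$ common independent sets $I\cap X_j$. Deleting it lowers $\Gamma$ by at least
\[
\frac{m\Gamma}{\Gamma'}-k\Bigl(\eta\Delta+C+\frac k\delta+2\Bigr)\ge\frac m{1+\eps},
\]
because $\Gamma'\le(1+4k^2/D)\Gamma$. We repeat until $\Delta\le\Delta_0$, using at most $(1+\eps)\Gamma$ colors in total. Theorem \ref{thm:greedy} colors the rest with $k\Delta_0$ more. \qed

\section{Conclusion}

We gave a polynomial-time list coloring algorithm for $k$ general matroids that, up to a factor $1+\eps$ and an additive logarithm, does not pay for the matroid of smallest chromatic number. Two gaps remain. First, Conjecture \ref{conj} asks to remove the error terms altogether when $k\ge3$. Second, our proof of Theorem \ref{thm:exist} uses a fixed point theorem and a common palette. We do not know whether its constant additive term can be achieved in polynomial time, or for lists.

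\end{document}
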